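\documentclass[11pt]{article}
\usepackage[a4paper,width=145mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{recipe}{Recipe}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calP}{\mathcal P}
\newcommand{\calA}{\mathcal A}
\newcommand{\power}{\mathfrak p}
\newcommand{\elem}{\mathfrak e}

\title{Root Numbers of $L$-Functions in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We turn a computation with power sums on the unitary group into theorems about individual $L$-functions. The computation shows that the determinant of a random unitary matrix is correlated with a product of many traces of low powers. Its arithmetic counterpart allows root numbers to be computed from very short sums over primes. There are two main results.

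The first is unconditional. The normalized Gauss sum of every Dirichlet character modulo $q$ can be computed to any fixed precision by a probabilistic algorithm in time $\exp(O(\sqrt{\log q\log\log q}))$. In particular, Kummer's cubic sum can be evaluated in this time. For prime $q$, the best previous bound known to us is $q^{1/2+o(1)}$. The result also holds for finite fields of fixed characteristic.

The second assumes the generalized Riemann hypothesis. The root number of every newform of fixed even weight on $\Gamma_0(q)$ can be computed in the same time from its Hecke eigenvalues at primes below $\exp(4\sqrt{\log q\log\log q})$. Neither result relies on a random matrix conjecture.
\end{abstract}

\section{Introduction}

Section~\ref{s:nt} describes the problem and earlier work on it. Section~\ref{s:rmt} contains the random matrix computation that suggests a solution, and Section~\ref{s:results} states our results. Throughout we write
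\[
e(x)=e^{2\pi ix},\qquad \calL(x)=\exp\sqrt{\log x\,\log\log x}\quad(x\ge16).
\]

\subsection{Root numbers and number theory}\label{s:nt}

An $L$-function of conductor $q$ has an Euler product and a functional equation $\Lambda(s)=\varepsilon\,\overline{\Lambda(1-\bar s)}$. The constant $\varepsilon$ is its root number. How much of the Euler product does one need in order to compute $\varepsilon$? The classical method evaluates both sides of a theta relation, which takes $q^{1/2+o(1)}$ coefficients and as much time (see \cite{Dok04}).

The problem is already difficult in degree one. For a primitive character $\chi$ modulo $q$, the root number is, up to a known power of $i$, equal to $\tau(\chi)/\sqrt q$, where
\[
\tau(\chi)=\sum_{x\bmod q}\chi(x)e(x/q).
\]
Gauss evaluated this sum for quadratic $\chi$, and there are closed formulas when $q$ is a higher power of a prime. For prime $q$ and characters of order three or more, we know of no general method that improves on $q^{1/2+o(1)}$. The cubic case goes back to Kummer. The cube $\tau(\chi)^3$ is easy to find, but the formula of Matthews \cite{Mat79} that selects the correct cube root is a product of $(q-1)/3$ factors. Van Dam and Seroussi \cite{vDS02} gave a polynomial-time \emph{quantum} algorithm for estimating Gauss sums, and showed that the problem is at least as hard as the discrete logarithm.

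Random matrix theory has suggested that few Euler factors should be enough for tasks of this kind. In unpublished work (see \cite[Section 1.1]{JL21}), Rubinstein and Sarnak view the computation of zeros and root numbers as an underdetermined moment problem for a random matrix. Booker, Hiary and Keating \cite{BHK15} bound the conductor of a quadratic character from below by applying the explicit formula to its twists. As far as we know, the subexponential running times in these approaches rest on the generalized Riemann hypothesis (GRH) together with random matrix conjectures.

\subsection{Root numbers and symmetric function theory}\label{s:rmt}

Riedtmann's thesis \cite{Rie18} computes averages over $U(N)$ by means of the Murnaghan--Nakayama rule and Schur orthogonality. It ends with the hope that such combinatorial arguments might lead to proofs in number theory, and not only to conjectures. We carry this out for the root number.

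Up to sign and conjugation, the root number of the characteristic polynomial of $g\in U(N)$ is $\det g$, which is the Schur function indexed by $\langle1^N\rangle$. Let $\lambda$ be a partition of $N$ with $l(\lambda)$ parts, and let $\power_\lambda(g)=\prod_i\operatorname{tr}g^{\lambda_i}$. The two tools just named give
\begin{equation}\label{e:rmt}
\int_{U(N)}\power_\lambda(g)\,\overline{\det g}\,dg=(-1)^{N-l(\lambda)},
\qquad
\int_{U(N)}|\power_\lambda(g)|^2\,dg=z_\lambda ,
\end{equation}
where $z_\lambda$ is the order of the centralizer of a permutation of cycle type $\lambda$. If $\lambda$ has $r$ parts equal to $m=N/r$, then $z_\lambda=m^rr!\le N^r$. Hence about $N^r$ random samples suffice to detect the correlation between $(\operatorname{tr}g^m)^r$ and $\det g$.

In the usual dictionary, $N$ corresponds to $\log q$, and $\operatorname{tr}g^m$ to a sum over primes of size $e^m$. Such a sum costs $e^m$ operations. The total cost $e^{N/r}N^r$ is $\calL(q)^2$ when $r=\sqrt{N/\log N}$.

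This is only a heuristic, and no proof below depends on it. The difficulty is that we are given one $L$-function and not a family. We create a family by twisting with characters whose Gauss sums we are able to compute, and we arrange that the analogue of the first integral in \eqref{e:rmt} can be evaluated rigorously.

\subsection{Overview of the new results}\label{s:results}

Our algorithms are probabilistic. They are correct with probability at least $2/3$ on \emph{every} input, and repetition makes the error probability as small as desired. Time means the expected number of bit operations. An oracle for a function returns its values to any requested number of bits.

\begin{thm}[Gauss sums]\label{t:gauss}
Given $q\ge16$, $\delta\in(0,1)$ and an oracle for a Dirichlet character $\chi$ modulo $q$, one can compute $\tau(\chi)/\sqrt q$ to within $\delta$ in time $\delta^{-3}\calL(q)^{O(1)}$.
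\end{thm}

No unproved hypothesis is needed. If $\chi$ is specified by its values on generators, the oracle can be simulated within the same time bound. Corollary~\ref{c:kummer} deduces a subexponential algorithm for Kummer's sum, and Theorem~\ref{t:ff} treats finite fields of fixed characteristic.

\begin{thm}[modular forms]\label{t:mod}
Assume GRH. Fix an even integer $k\ge2$, and let $q$ be sufficiently large in terms of $k$. Let $f$ be any newform of weight $k$ on $\Gamma_0(q)$. Given $q$ and an oracle for the Hecke eigenvalues $\lambda_f(p)$ at the primes $p\le\calL(q)^4$, one can compute the root number of $L(s,f)$ in time $\calL(q)^{O(1)}$.
\end{thm}

For an elliptic curve given by an equation, the root number is already accessible by factoring the discriminant. In Theorem~\ref{t:mod} there is no equation: the algorithm sees only the level and a short initial segment of the Euler product.

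Several ingredients have precedents. The correlation between root numbers and coefficients whose index is near the conductor is the murmuration phenomenon \cite{HLOP22,LOP23,Zub23}. Twisting in order to gain information on a single $L$-function appears in \cite{BHK15}. Multiplication by a random unit and the trade-off that leads to $\calL(q)$ come from index calculus \cite{Pom87}. Isolating one form in a spectral sum by averaging over the index of the coefficient is the idea behind amplification and behind \cite{Ven04,Her12}. Our contribution is to express one root number as the mean of a random variable that is both small and cheap to sample.

\subsection{Structure of this paper}

Section~\ref{s:back} collects the background. Sections~\ref{s:one} and~\ref{s:two} treat degrees one and two. Each gives a recipe for a random variable and determines its mean and its size. Section~\ref{s:end} discusses what remains open.

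\section{Background and notation}\label{s:back}

The symbol $\E_\psi$ denotes the average over all $\varphi(c)$ Dirichlet characters $\psi$ to a given modulus $c$. A bar over an integer denotes its inverse to the modulus indicated by the context. For a random variable $Z$ we write $\|Z\|_{3/2}=(\E|Z|^{3/2})^{2/3}$.

\subsection{Gauss sums}

Orthogonality of characters gives
\begin{equation}\label{e:orth}
e(x/c)=\E_\psi\,\tau(\bar\psi)\psi(x)\qquad\text{if }(x,c)=1 .
\end{equation}
Suppose that $\psi$ is induced by the primitive character $\psi^*$ modulo $c^*$, and put $d=c/c^*$. Then \cite[Section 3.4]{IK04}
\begin{equation}\label{e:imprim}
\tau(\psi)=\mu(d)\psi^*(d)\tau(\psi^*),\qquad |\tau(\psi^*)|=\sqrt{c^*}.
\end{equation}
In particular $|\tau(\psi)|\le\sqrt c$. For a prime $p$, define
\[
\kappa_\psi(p)=
\begin{cases}
\overline{\psi^*(p)}&\text{if }p\nmid d,\\
(1-p)\,\overline{\psi^*(p)}&\text{if }p\mid d.
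\end{cases}
\]

\begin{lem}[Kloosterman sums]\label{l:kloost}
Let $S(m,n;c)=\sum_{(x,c)=1}e((mx+n\bar x)/c)$. If $a$ is squarefree and $(q,c)=1$, then
\[
S(a\bar q,1;c)=\E_\psi\Big[\tau(\psi)^2\psi(q)\prod_{p\mid a}\kappa_\psi(p)\Big].
\]
\end{lem}

\begin{proof}
By \eqref{e:orth}, $e(\bar x/c)=\E_\psi\tau(\psi)\psi(x)$. Substituting $x\mapsto qx$, we obtain
\[
S(a\bar q,1;c)=\E_\psi\Big[\tau(\psi)\psi(q)\sum_{x\bmod c}\psi(x)e(ax/c)\Big].
\]
If $\tau(\psi)\ne0$, then $d$ is squarefree and coprime to $c^*$. By the Chinese remainder theorem, the inner sum is then the product of $\psi^*(d)\overline{\psi^*(a)}\tau(\psi^*)$ and the Ramanujan sum modulo $d$ at $a$. The latter equals $\mu(d)\prod_{p\mid(a,d)}(1-p)$. Now apply \eqref{e:imprim}.
\end{proof}

\subsection{Auxiliary algorithms}

\begin{lem}[factoring and discrete logarithms, \cite{LP92,Pom87}]\label{l:alg}
Integers up to $x$ can be factored, and discrete logarithms modulo primes up to $x$ can be computed, in time $\calL(x)^{O(1)}$. Both statements are unconditional.
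\end{lem}

Discrete logarithms lift from primes to prime powers in polynomial time. Hence for $c\le x$, each of the following tasks takes time $\calL(x)^{O(1)}$: decomposing $(\Z/c\Z)^\times$ into cyclic groups, drawing a uniformly random character modulo $c$, finding its conductor, and evaluating it exactly at a given integer.

An integer is called \emph{powerful} if each of its prime factors divides it at least twice. The next lemma is the classical method of stationary phase \cite[Section 12.3]{IK04}.

\begin{lem}[powerful moduli]\label{l:powerful}
If $\ell\ge16$ is powerful and $\psi$ is a character modulo $\ell$, then $\tau(\psi)$ can be computed in closed form in time $\calL(\ell)^{O(1)}$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:alg} and the Chinese remainder theorem, we may assume that the modulus is $p^n$ with $n\ge2$. Put $\alpha=\lfloor n/2\rfloor$ and $\beta=n-\alpha$. Since $2\beta\ge n$, there is an integer $A$ with $\psi(1+zp^\beta)=e(Az/p^\alpha)$ for all $z$. Writing $x=x_0(1+zp^\beta)$ and summing over $z$ gives
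\[
\tau(\psi)=p^\alpha\sum_{\substack{x_0\bmod p^\beta\\ x_0\equiv-A\ (p^\alpha)}}\psi(x_0)\,e(x_0/p^n).
\]
This sum has at most three terms unless $n$ is odd and $p\ge5$. In that case choose $A$ so that $\psi(v)=e(A\log_p(v)/p^n)$ for $v\equiv1\pmod p$, where $\log_p$ is the $p$-adic logarithm. The sum vanishes if $p\mid A$. Otherwise put $x_0=-A(1+zp^\alpha)$. As $\log_p(1+zp^\alpha)\equiv zp^\alpha-z^2p^{2\alpha}/2 \pmod{p^n}$, we get
\[
\tau(\psi)=p^\alpha\,\psi(-A)\,e(-A/p^n)\sum_{z\bmod p}e(-\bar2Az^2/p).
\]
The last sum is a quadratic Gauss sum, whose value is known.
\end{proof}

\subsection{Two tools for bounding errors}

\begin{lem}[sampling]\label{l:sample}
Let $Z$ be a complex random variable with $\|Z\|_{3/2}\le K$, and let $\delta>0$ and $0<\eta<1/2$. From $O\big((1+K/\delta)^3\log(1/\eta)\big)$ independent samples one can find $\E Z$ to within $\delta$, with probability at least $1-\eta$.
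\end{lem}

\begin{proof}
Independent centered real variables satisfy $\E|\sum Y_i|^{3/2}\le2\sum\E|Y_i|^{3/2}$ \cite{vBE65}. Therefore the mean of $M$ samples differs from $\E Z$ by $O(KM^{-1/3})$ in the norm $\|\cdot\|_{3/2}$. By Markov's inequality, $O((1+K/\delta)^3)$ samples give accuracy $\delta/2$ with probability $3/4$. Repeat this $O(\log(1/\eta))$ times, and take the medians of the real and imaginary parts.
\end{proof}

We write $\elem_j$ and $\power_j$ for the elementary and power sum symmetric polynomials.

\begin{lem}[elementary symmetric polynomials]\label{l:elem}
If the complex numbers $x_i$ satisfy $|\sum x_i|\le R$ and $\sum|x_i|^2\le R^2$, then $|\elem_j(x)|\le R^j$ for all $j\ge0$.
\end{lem}

\begin{proof}
The hypotheses imply that $|\power_n(x)|\le R^n$ for every $n\ge1$. Now use $\elem_j=\sum_{|\lambda|=j}(-1)^{j-l(\lambda)}z_\lambda^{-1}\power_\lambda$ and $\sum_{|\lambda|=j}z_\lambda^{-1}=1$ \cite[Section I.2]{Mac95}.
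\end{proof}

\section{Root numbers of Dirichlet $L$-functions}\label{s:one}

\subsection{The recipe}

Let $\chi$ be a character modulo $q$, where $q$ is large. Put
\[
r=4\Big\lceil\sqrt{\log q/\log\log q}\,\Big\rceil,\qquad y=q^{11/r}.
\]
Both $y$ and $(\log q)^r$ are $\calL(q)^{O(1)}$, and $y$ exceeds any fixed power of $\log q$. Let $\calP$ be the set of primes in $(y/2,y]$ that do not divide $q$, and let $P=|\calP|$. The prime number theorem gives
\begin{equation}\label{e:P}
\frac{y}{4\log y}\le P\le\frac{y}{\log y}.
\end{equation}

\begin{recipe}[degree one]
Define a random variable $Z$ as follows.
\begin{enumerate}
\item Draw $b$ uniformly from $(\Z/q\Z)^\times$.
\item Choose integers $n_1\equiv\bar b$ and $n_2\equiv b\pmod q$ in $(q^2,2q^2]$ that have no prime factor in $\calP$. Put $\ell=n_1^2n_2^3$.
\item Draw a character $\psi$ modulo $\ell$ uniformly, and put
\[
D_j=\frac1P\sum_{p\in\calP}\chi(p)\psi(p)\Big(\frac py\Big)^j\qquad(j\ge0).
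\]
\item Set
\[
Z=\frac{\varphi(q)}{\sqrt q}\;\bar\chi(\ell)\,\bar\psi(-q)\,\tau(\bar\psi)
\sum_{j\ge0}\frac{1}{j!}\Big(\frac{2\pi i\,y^r}{q\ell}\Big)^jD_j^{\,r}.
\]
\end{enumerate}
\end{recipe}

The second step can always be carried out. Each residue class modulo $q$ has $q$ representatives in $(q^2,2q^2]$. By \eqref{e:P}, the proportion of them with a prime factor in $\calP$ is at most $\sum_{p\in\calP}(1/p+1/q)<1/2$. The resulting modulus $\ell$ is powerful, has no prime factor in $\calP$, and satisfies
\begin{equation}\label{e:ell}
\ell\equiv b\pmod q,\qquad q^{10}<\ell\le32q^{10}.
\end{equation}
Thus $\ell$ is uniformly distributed modulo $q$, and yet its own Gauss sums are easy to compute.

The next two propositions are the counterparts of the two integrals in \eqref{e:rmt}.

\begin{prop}[mean]\label{p:mean}
We have $\E Z=\tau(\chi)/\sqrt q$.
\end{prop}

\begin{proof}
Let $\E_a$ denote the average over $a=p_1\cdots p_r$, where the $p_i$ are independent and uniform in $\calP$. Every such $a$ is coprime to $q\ell$. We have $D_j^r=\E_a\,\chi(a)\psi(a)(a/y^r)^j$, so summing the exponential series gives
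\[
Z=\frac{\varphi(q)}{\sqrt q}\,\E_a\Big[\chi(a\bar\ell)\;\tau(\bar\psi)\,\psi(-a\bar q)\;e\Big(\frac a{q\ell}\Big)\Big].
\]
Here $\bar\ell$ is taken modulo $q$, and $\bar q$ modulo $\ell$. By \eqref{e:orth}, averaging over $\psi$ replaces $\tau(\bar\psi)\psi(-a\bar q)$ by $e(-a\bar q/\ell)$. Since $\ell\bar\ell+q\bar q\equiv1\pmod{q\ell}$, it follows that
\begin{equation}\label{e:cond}
\E_\psi Z=\frac{\varphi(q)}{\sqrt q}\,\E_a\big[\chi(a\bar\ell)\,e(a\bar\ell/q)\big].
\end{equation}
The law of $a$ does not depend on $b$. For each fixed $a$, the class $a\bar\ell=a\bar b$ is uniform in $(\Z/q\Z)^\times$. Hence the mean of $\chi(a\bar\ell)e(a\bar\ell/q)$ over $b$ is $\tau(\chi)/\varphi(q)$.
\end{proof}

The polynomial $D_j^r$ is longer than $\ell$, so orthogonality does not control its second moment. A slightly lower moment is enough.

\begin{prop}[size]\label{p:size}
We have $\|Z\|_{3/2}\le6e^{2\pi}(44\log q)^{r/2}=\calL(q)^{O(1)}$.
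\end{prop}

\begin{proof}
Fix $\ell$ and put $v=3r/4$, which is an integer. Write $D_j^v=P^{-v}\sum_ac(a)\psi(a)$. Each $a$ that occurs is coprime to $\ell$ and is at most $y^v=q^{33/4}<\ell$. Moreover, $|c(a)|$ is at most the number $n(a)$ of ordered factorizations of $a$ into $v$ primes from $\calP$. Since $n(a)\le v!$ and $\sum_an(a)=P^v$, orthogonality gives
\[
\E_\psi|D_j|^{2v}=P^{-2v}\sum_a|c(a)|^2\le v!\,P^{-v}\le(r/P)^v .
\]
As $2v=3r/2$, this means that
\begin{equation}\label{e:Dr}
\|D_j^r\|_{3/2}\le(r/P)^{r/2}.
\end{equation}
We also have $|\tau(\bar\psi)|\le\sqrt\ell\le6q^5$ and $y^r\le q\ell$. Minkowski's inequality and \eqref{e:P} therefore yield
\[
\|Z\|_{3/2}\le6e^{2\pi}q^{11/2}\Big(\frac{4r\log y}{y}\Big)^{r/2}.
\]
Finally, $y^{r/2}=q^{11/2}$ and $r\log y=11\log q$.
\end{proof}

\subsection{The results}

\begin{proof}[Proof of Theorem~\ref{t:gauss}]
If $q$ is bounded or $\delta<1/q$, sum the series for $\tau(\chi)$ directly. Otherwise, Propositions~\ref{p:mean} and~\ref{p:size} and Lemma~\ref{l:sample} show that $\delta^{-3}\calL(q)^{O(1)}$ samples of $Z$ suffice. It remains to produce one sample, to within $q^{-2}$, in time $\calL(q)^{O(1)}$.

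We find $\varphi(q)$ by factoring, and $b$, $n_1$, $n_2$ by random trials. Lemma~\ref{l:alg} allows us to draw $\psi$ and to evaluate it at $-q$ and at the $P\le y$ primes of $\calP$. Lemma~\ref{l:powerful} gives $\tau(\bar\psi)$. The factor in front of the series is at most $6q^{11/2}$ in absolute value, and $|D_j|\le1$. Hence $O(\log q)$ terms of the series and $O(\log q)$ bits of precision are enough.
\end{proof}

\begin{cor}[Kummer's sum]\label{c:kummer}
For a prime $q\equiv1\pmod3$ with $q\ge16$, the sum $\sum_{x\bmod q}e(x^3/q)$ can be computed to $B$ bits in time $\calL(q)^{O(1)}+B^{O(1)}$.
\end{cor}

\begin{proof}
In polynomial time we can write $q=\varpi\bar\varpi$ in $\Z[e(1/3)]$ with $\varpi\equiv2\pmod3$, and evaluate the cubic residue character $\chi$ modulo $\varpi$. The sum equals $2\operatorname{Re}\tau(\chi)$, and $\tau(\chi)^3=q\varpi$ \cite[Chapters 8 and 9]{IR90}. The three candidates for $\tau(\chi)/\sqrt q$ are at mutual distance $\sqrt3$. Theorem~\ref{t:gauss} with $\delta=1/2$ selects the right one, which can then be computed to any precision.
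\end{proof}

\begin{rem}
The algorithm queries $\chi$ at small primes and at the random residues $b$. Under GRH the latter are unnecessary if $\delta\ge1/q$. Fix $\ell$ to be the first power exceeding $q^{10}$ of the least prime that does not divide $q$. This changes Proposition~\ref{p:size} by a factor $O(\sqrt{\log q})$. Expanding \eqref{e:cond} in the characters $\xi$ modulo $q$ gives
\[
\E_\psi Z=\frac1{\sqrt q}\sum_\xi\tau(\chi\bar\xi)\,\bar\xi(\ell)\Big(\frac1P\sum_{p\in\calP}\xi(p)\Big)^r .
\]
GRH bounds the inner sum by $O(\sqrt y\log^2q)$ for nonprincipal $\xi$. These characters thus contribute $q^{1-11/2}\calL(q)^{O(1)}$ in total.
\end{rem}

\subsection{Finite fields of fixed characteristic}

\begin{thm}[finite fields]\label{t:ff}
Fix a prime $h$. Given a multiplicative character and a nontrivial additive character of $\F_{h^n}$, their Gauss sum divided by $h^{n/2}$ can be computed to within $\delta$ in time $\delta^{-3}\exp(O_h(\sqrt{n\log n}))$.
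\end{thm}

\begin{proof}
Let $n$ be large, and present the field as $\F_h[x]/(q)$ with $\deg q=n$. For a Laurent series $u$ in $1/x$, put $e(u)=\exp(2\pi iu_{-1}/h)$, where $u_{-1}$ is the coefficient of $x^{-1}$. Changing the additive character multiplies the Gauss sum by a value of $\chi$, so we may use $a\mapsto e(a/q)$.

Take $r=4\lceil\sqrt{n/\log n}\rceil$ and $m=\lfloor(11n-2)/r\rfloor$. Let $\calP$ consist of the monic irreducible polynomials of degree $m$, so that $h^m/(2m)\le P\le h^m/m$. Follow the recipe with $n_1,n_2$ monic of degree $2n$. At most a proportion $1/m$ of the candidates has a factor in $\calP$. Then $\deg\ell=10n$.

A product $a$ of $r$ elements of $\calP$ has degree at most $\deg(q\ell)-2$, so $e(a/(q\ell))=1$. We therefore keep only the term $j=0$ and put
\[
Z=(h^n-1)h^{-n/2}\,\bar\chi(\ell)\bar\psi(-q)\tau(\bar\psi)D_0^r .
\]
The proof of Proposition~\ref{p:mean} shows that $\E Z=\tau(\chi)h^{-n/2}$. Since $3rm/4<\deg\ell$, the bound \eqref{e:Dr} also holds. Hence
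\[
\|Z\|_{3/2}\le h^{11n/2}(2rm\,h^{-m})^{r/2}\le h^{r/2+1}(22n)^{r/2}.
\]
Both this bound and $P$ are $\exp(O_h(\sqrt{n\log n}))$.

It remains to sample $Z$. Polynomials are factored in polynomial time, and discrete logarithms in the residue fields take quasi-polynomial time \cite{KW22}. Generators of their multiplicative groups are found after factoring the group orders by Lemma~\ref{l:alg}. The groups of principal units are filtered by $\F_h$-vector spaces and are handled by linear algebra.

Finally, let $p$ be an irreducible factor of $\ell$. The proof of Lemma~\ref{l:powerful} reduces the local Gauss sum to a single term if the exponent of $p$ is even. If the exponent is $2\alpha+1$, it leaves either zero or a sum over $z\in\F_h[x]/(p)$ of
\[
U(z)=\psi(1+zp^\alpha)\,e(-Az/p^{\alpha+1}).
\]
We have $U(z)U(z')=U(z+z')\psi(1+zz'p^{2\alpha})$, and the last factor is a symmetric bilinear pairing. Decompose the space orthogonally into blocks of dimension at most two. The sum then factors into sums with at most $h^2$ terms each.
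\end{proof}

\section{Root numbers of modular forms}\label{s:two}

In this section $k\ge2$ is a fixed even integer on which implied constants may depend. We assume that $q$ is large and that GRH holds.

\subsection{Background on modular forms}

Write $g(z)=\sum\rho_g(n)n^{(k-1)/2}e(nz)$ for a cusp form $g$ of weight $k$ on $\Gamma_0(q)$. Let $(g|W)(z)=q^{-k/2}z^{-k}g(-1/(qz))$, which defines a unitary involution $W$. The newform $f$ has real coefficients $\rho_f(n)=\lambda_f(n)$, and $|\lambda_f(p)|\le2$ by Deligne's theorem. Its root number $\varepsilon_f=\pm1$ is determined by $i^kf|W=\varepsilon_ff$. We use three standard facts.

\medskip\noindent\emph{The Petersson formula.}
Put $C_k=\Gamma(k-1)/(4\pi)^{k-1}$, and let $g$ run over an orthonormal basis of the cusp forms. For the pair of cusps $\infty$ and $0$, the formula reads (\cite[Section 4]{DI82}, \cite[Chapter 3]{Iwa97})
\begin{equation}\label{e:pet}
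i^kC_k\sum_g\rho_g(a)\overline{\rho_{g|W}(1)}
=\frac{2\pi}{\sqrt q}\sum_{(c,q)=1}\frac{S(a\bar q,1;c)}{c}\,J_{k-1}\Big(\frac{4\pi\sqrt a}{c\sqrt q}\Big).
\end{equation}
The formula at the cusp $\infty$, together with Weil's bound, gives $\sum_g|\rho_g(1)|^2\ll1$. As $W$ is unitary, it follows that
\begin{equation}\label{e:mass}
\sum_g|\rho_g(1)\rho_{g|W}(1)|\ll1 .
\end{equation}

\medskip\noindent\emph{The norm of a newform.}
The Rankin--Selberg formula and the standard upper bound for the symmetric square $L$-function at $1$ give (see \cite[Section 5.12]{IK04})
\begin{equation}\label{e:norm}
\langle f,f\rangle\ll q(\log q)^4 .
\end{equation}

\medskip\noindent\emph{Sums over primes.}
Let $2\le x\le q$. Let $g$ be a newform of weight $k$ and level dividing $q$, let $\xi$ be a primitive character of conductor at most $q^{12}$, and let $|t|\le q^{20}$. GRH for $L(s,f\times g)$ and $L(s,f\otimes\xi)$ implies \cite[Theorem 5.15]{IK04} that
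\begin{equation}\label{e:grh}
\begin{aligned}
\sum_{p\le x}\lambda_f(p)\lambda_g(p)\log p&=\mathbf 1_{g=f}\,x+O(\sqrt x\log^2q),\\
\sum_{p\le x}\lambda_f(p)\xi(p)p^{it}\log p&=O(\sqrt x\log^2q).
\end{aligned}
\end{equation}
This is our only use of GRH.

\subsection{An explicit formula for the root number}

We now put
\[
r=\Big\lceil\sqrt{\log q/\log\log q}\,\Big\rceil,\qquad y=q^{4/r}\le\calL(q)^4 .
\]
Let $\calP$ be the set of primes in $(y/2,y]$ that do not divide $q$. Let $\calA$ be the set of products of $r$ \emph{distinct} primes from $\calP$. Finally, let $R=C\sqrt y\log^2q$ with a sufficiently large constant $C$, so that
\begin{equation}\label{e:R}
R^r=q^2\calL(q)^{O(1)}.
\end{equation}
Consider the sum
\[
\Sigma=\frac{2\pi}{\sqrt q}\sum_{(c,q)=1}\frac1c\sum_{a\in\calA}\lambda_f(a)\,S(a\bar q,1;c)\,J_{k-1}\Big(\frac{4\pi\sqrt a}{c\sqrt q}\Big).
\]
It depends on $f$ only through the numbers $\lambda_f(p)$ with $p\in\calP$.

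\begin{prop}[explicit formula]\label{p:explicit}
There is a real number $V\ge q^3\calL(q)^{-O(1)}$ such that $\Sigma=\varepsilon_fV+O(R^r)$.
\end{prop}

\begin{proof}
In \eqref{e:pet}, choose a basis that contains $f/\sqrt{\langle f,f\rangle}$ and consists of eigenforms for the Hecke operators of index coprime to $q$. Then $\rho_g(a)=\rho_g(1)\prod_{p\mid a}\lambda_g(p)$ for $a\in\calA$, and therefore
\[
\Sigma=i^kC_k\sum_g\rho_g(1)\overline{\rho_{g|W}(1)}\;\elem_r\big(\lambda_f(p)\lambda_g(p):p\in\calP\big).
\]
By multiplicity one, every other member of the basis has the eigenvalues of a newform different from $f$. For such a member, \eqref{e:grh} and partial summation give $|\sum_{p\in\calP}\lambda_f(p)\lambda_g(p)|\le R$. The sum of the squares of the terms is at most $16y\le R^2$. By Lemma~\ref{l:elem} and \eqref{e:mass}, these members contribute $O(R^r)$.

The remaining term is $\varepsilon_fV$, where
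\[
V=\frac{C_k}{\langle f,f\rangle}\,\elem_r\big(\lambda_f(p)^2:p\in\calP\big).
\]
By \eqref{e:grh} we have $\sum_{p\in\calP}\lambda_f(p)^2\ge y/(3\log y)$, and each term lies in $[0,4]$. Choosing $r$ distinct primes one after another, we find that
\[
\elem_r\big(\lambda_f(p)^2:p\in\calP\big)\ge\frac1{r!}\Big(\frac{y}{3\log y}-4r\Big)^r
\ge\Big(\frac y{4r\log y}\Big)^r=\frac{q^4}{(16\log q)^r}.
\]
The lower bound for $V$ follows from \eqref{e:norm}.
\end{proof}

\subsection{The recipe}

To separate the prime factors of $a$ inside the Bessel function, we use its Mellin transform. For real $t$, put
\[
s=s(t)=-1+\frac1{\log q}+it,\qquad
w(t)=\frac{2^{s-1}}{2\pi}\,\frac{\Gamma\big(\frac{k-1+s}2\big)}{\Gamma\big(\frac{k+1-s}2\big)} .
\]
Since $-(k-1)<\operatorname{Re}s<0$, Mellin inversion and Stirling's formula give
\begin{equation}\label{e:mellin}
J_{k-1}(x)=\int_{-\infty}^\infty w(t)x^{-s}\,dt,\qquad
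w(t)\ll(1+|t|)^{-2+1/\log q}\log q .
\end{equation}

\begin{recipe}[degree two]
Define a random variable $Z$ as follows.
\begin{enumerate}
\item Draw an integer $c\in[1,q^{12}]$ with probability $1/(Hc)$. Independently, draw $t\in[-q^{20},q^{20}]$ with density $1/(H'(1+t^2))$. Here $H\ll\log q$ and $H'\le\pi$ are the normalizing constants.
\item Draw a character $\psi$ modulo $c$ uniformly, and put
\[
x_p=\lambda_f(p)\,\kappa_\psi(p)\,(p/y)^{-s/2}\qquad(p\in\calP).
\]
\item Set $Z=0$ if $(c,q)>1$. Otherwise set
\[
Z=HH'(1+t^2)w(t)\,\frac{2\pi}{\sqrt q}\Big(\frac{4\pi q^{3/2}}c\Big)^{-s}\tau(\psi)^2\psi(q)\,\elem_r(x_p:p\in\calP).
\]
\end{enumerate}
\end{recipe}

\begin{prop}[mean]\label{p:mean2}
We have $\E Z=\Sigma+O(2^rq)$.
\end{prop}

\begin{proof}
As $y^r=q^4$, every $a\in\calA$ satisfies
\[
\frac{4\pi\sqrt a}{c\sqrt q}=\frac{4\pi q^{3/2}}c\prod_{p\mid a}\Big(\frac py\Big)^{1/2}.
\]
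Insert \eqref{e:mellin} and Lemma~\ref{l:kloost} into the definition of $\Sigma$. The part with $c\le q^{12}$ and $|t|\le q^{20}$ is exactly $\E Z$.

To bound the rest, note that $\sum_{a\in\calA}|\lambda_f(a)|\le2^rq^4$. Weil's bound gives $S(a\bar q,1;c)\ll c^{2/3}$, and $J_{k-1}(x)\ll x$. Thus the terms with $c>q^{12}$ contribute
\[
\ll2^rq^4\sum_{c>q^{12}}q\,c^{-4/3}\ll2^rq .
\]
For $c\le q^{12}$, the range $|t|>q^{20}$ contributes $O(q^{3/2-20}\log q)$ to each Bessel function. With the trivial bound $|S(a\bar q,1;c)|\le c$, its total contribution is $O(2^rq^{4+12+1-20}\log q)$, which is negligible.
\end{proof}

\begin{prop}[size]\label{p:size2}
We always have $|Z|\le q^3\calL(q)^{O(1)}$.
\end{prop}

\begin{proof}
We may assume that $\tau(\psi)\ne0$, so that $|\tau(\psi)|^2=c/d$ in the notation of \eqref{e:imprim}. Let $\calP'$ be the set of primes in $\calP$ that divide $d$. It has $O(\log q)$ elements, and $|x_p|\le2p$ for each of them.

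For the other primes, \eqref{e:grh} and partial summation give
\[
\Big|\sum_{p\in\calP\setminus\calP'}x_p\Big|\le R,\qquad
\sum_{p\in\calP\setminus\calP'}|x_p|^2\le4y\le R^2 .
\]
Expand $\elem_r$ according to the primes taken from $\calP'$, and apply Lemma~\ref{l:elem} to the remaining variables. Since $R\ge4$, this yields
\[
|\elem_r(x_p:p\in\calP)|\le R^r\prod_{p\in\calP'}\Big(1+\frac{2p}R\Big)\le R^rd .
\]
Consequently $|\tau(\psi)^2\elem_r|\le cR^r$.

In the ranges of the recipe, $(1+t^2)w(t)\ll\log q$ and $|(4\pi q^{3/2}/c)^{-s}|\ll q^{3/2}/c$. Hence $Z\ll qR^r\log^2q$, and \eqref{e:R} completes the proof.
\end{proof}

\subsection{The result}

\begin{proof}[Proof of Theorem~\ref{t:mod}]
By \eqref{e:R} and Propositions~\ref{p:explicit}--\ref{p:size2}, there is a constant $K$ such that, for large $q$,
\[
\varepsilon_f\operatorname{Re}\E Z\ge q^3\calL(q)^{-K},\qquad |Z|\le q^3\calL(q)^K .
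\]
By Chebyshev's inequality, the mean of $M=O(\calL(q)^{4K})$ samples lies within $\frac13q^3\calL(q)^{-K}$ of $\E Z$ with probability at least $9/10$. If each sample is computed to the same accuracy, then the real part of the mean has the sign $\varepsilon_f$.

Lemma~\ref{l:alg} allows us to draw $\psi$, to find $\psi^*$ and $d$, and to evaluate these characters. The number $\elem_r$ is a coefficient of the polynomial $\prod_{p\in\calP}(1+x_pT)$, so it takes $O(ry)$ arithmetic operations. The remaining factors other than $\tau(\psi)$ take polynomial time. The derivatives of $Z$ with respect to $t$ and the $\lambda_f(p)$ are bounded by $q^{O(1)}$, so $O(\log q)$ bits of precision suffice.

The modulus $c$ need not be powerful, and here we use Theorem~\ref{t:gauss}. Apply it to $\psi^*$ with $\delta=\calL(q)^{-2K}/20$, summing directly if $c^*<16$. By \eqref{e:imprim}, this changes $Z$ by at most $3\delta|Z|$. Repeating each call $O(\log M)$ times and taking medians, we make all $M$ calls succeed with probability at least $9/10$. Since $c\le q^{12}$, the total time is $\calL(q)^{O(1)}$.
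\end{proof}

\section{Ideas for further applications}\label{s:end}

\subsection{The matrix computation and the algorithms in comparison}

The proof in degree one follows \eqref{e:rmt} closely. The power $D_0^r$ takes the place of $(\operatorname{tr}g^m)^r$, and the condition $|\lambda|=N$ becomes the requirement that $y^r$ be comparable to the twisted modulus $q\ell$. The bound $(44\log q)^{r/2}$ in Proposition~\ref{p:size} corresponds to $z_\lambda^{1/2}\le N^{r/2}$. The random matrix computation thus predicts both the estimator and its cost. For the second integral in \eqref{e:rmt} we need only an upper bound, and only for a lower moment, which is why no conjecture about zeros enters.

\subsection{Open questions}

Our algorithms use randomness, and we do not know how to remove it, even under GRH. We have also not treated degree three or more. There, twisting by characters leads to hyper-Kloosterman sums. The size of the resulting random variable should again be controlled by GRH, but we lack a substitute for \eqref{e:pet} with which to evaluate its mean. Finally, it would be interesting to know whether Gauss sums can be computed, even heuristically, as fast as the number field sieve computes discrete logarithms.

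\begin{thebibliography}{HLOP22}

\bibitem[BHK15]{BHK15} A.~R. Booker, G.~A. Hiary and J.~P. Keating. Detecting squarefree numbers. \emph{Duke Math. J.} 164 (2015).

\bibitem[DI82]{DI82} J.-M. Deshouillers and H. Iwaniec. Kloosterman sums and Fourier coefficients of cusp forms. \emph{Invent. Math.} 70 (1982).

\bibitem[Dok04]{Dok04} T. Dokchitser. Computing special values of motivic $L$-functions. \emph{Experiment. Math.} 13 (2004).

\bibitem[Her12]{Her12} P.~E. Herman. The functional equation and beyond endoscopy. \emph{Pacific J. Math.} 260 (2012).

\bibitem[HLOP22]{HLOP22} Y.-H. He, K.-H. Lee, T. Oliver and A. Pozdnyakov. Murmurations of elliptic curves. arXiv:2204.10140.

\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem[IR90]{IR90} K. Ireland and M. Rosen. \emph{A Classical Introduction to Modern Number Theory}, second edition. Springer, 1990.

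\bibitem[Iwa97]{Iwa97} H. Iwaniec. \emph{Topics in Classical Automorphic Forms}. American Mathematical Society, 1997.

\bibitem[JL21]{JL21} K. Johansson and G. Lambert. Multivariate normal approximation for traces of random unitary matrices. \emph{Ann. Probab.} 49 (2021). arXiv:2002.01879.

\bibitem[KW22]{KW22} T. Kleinjung and B. Wesolowski. Discrete logarithms in quasi-polynomial time in finite fields of fixed characteristic. \emph{J. Amer. Math. Soc.} 35 (2022).

\bibitem[LOP23]{LOP23} K.-H. Lee, T. Oliver and A. Pozdnyakov. Murmurations of Dirichlet characters. arXiv:2307.00256.

\bibitem[LP92]{LP92} H.~W. Lenstra and C. Pomerance. A rigorous time bound for factoring integers. \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem[Mac95]{Mac95} I.~G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}, second edition. Oxford University Press, 1995.

\bibitem[Mat79]{Mat79} C.~R. Matthews. Gauss sums and elliptic functions I. The Kummer sum. \emph{Invent. Math.} 52 (1979).

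\bibitem[Pom87]{Pom87} C. Pomerance. Fast, rigorous factorization and discrete logarithm algorithms. In \emph{Discrete Algorithms and Complexity}. Academic Press, 1987.

\bibitem[Rie18]{Rie18} H. Riedtmann. \emph{Combinatorial Structures in Random Matrix Theory Predictions for $L$-Functions}. Dissertation, Universit\"at Z\"urich, 2018.

\bibitem[vBE65]{vBE65} B. von Bahr and C.-G. Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} 36 (1965).

\bibitem[vDS02]{vDS02} W. van Dam and G. Seroussi. Efficient quantum algorithms for estimating Gauss sums. arXiv:quant-ph/0207131.

\bibitem[Ven04]{Ven04} A. Venkatesh. ``Beyond endoscopy'' and special forms on GL(2). \emph{J. Reine Angew. Math.} 577 (2004).

\bibitem[Zub23]{Zub23} N. Zubrilina. Murmurations. arXiv:2310.07681.

\end{thebibliography}
\end{document}
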